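\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\op}{\operatorname}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\op{SL}}
\newcommand{\SO}{\op{SO}}
\newcommand{\Div}{\op{Div}}
\newcommand{\tr}{\op{tr}}
\newcommand{\diag}{\op{diag}}
\newcommand{\ba}{\backslash}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
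\newcommand{\sd}{\mathsf d}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[A growth gap in $\SL(3,\R)$]{A growth gap beyond property (T) for Zariski dense subgroups of $\SL(3,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a discrete subgroup of $\SL(3,\R)$ of infinite covolume, $\psi_\Ga$ its growth indicator function, and $\rho$ the half-sum of the positive roots. Property (T) gives $\psi_\Ga\le\frac32\rho$, and $\SL(2,\Z)\ltimes\Z^2$ shows that this constant is optimal. We prove that there is an absolute constant $\e>0$ such that
$$\psi_\Ga\le\left(\tfrac32-\e\right)\rho$$
unless $\Ga$ lies in a maximal parabolic subgroup and contains a lattice of its unipotent radical. In particular, the improved bound holds for every Zariski dense $\Ga$. This answers a question of Fr\k{a}czyk and Oh for $\SL(3,\R)$; they showed that no such gap exists in $\SO(n,2)$. We deduce uniform improvements of the property (T) bounds for the spectrum of $\Ga\ba\SL(3,\R)$.
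\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G=\SL(3,\R)$, $K=\SO(3)$ and $X=G/K$, with base point $o=[K]$. Let $\fp$ be the space of traceless symmetric matrices, with $|B|^2=\tr B^2$. We normalize the metric on $X$ so that $t\mapsto\exp(tB)o$ has speed $|B|$. Let $\fa\subset\fp$ be the diagonal subspace, $A=\exp\fa$, $\fa^+=\{v_1\ge v_2\ge v_3\}$, and let $\mu:G\to\fa^+$ be the Cartan projection. The half-sum of the positive roots is $\rho(v)=v_1-v_3$, so that $e^{\rho(\mu(g))}=\|g\|\|g^{-1}\|$ for the operator norm.

For a discrete subgroup $\Ga<G$, Quint's growth indicator function \cite{Q1} is
$$\psi_\Ga(v)=|v|\inf_{\mathcal C\ni v}\tau_{\mathcal C},$$
where $\mathcal C$ runs over the open cones containing $v$ and $\tau_{\mathcal C}$ is the abscissa of convergence of $\sum_{\mu(\ga)\in\mathcal C}e^{-s|\mu(\ga)|}$. We write
$$\delta_\Ga=\delta_{\Ga,\rho}=\inf\Big\{s\ge0:\sum_{\ga\in\Ga}(\|\ga\|\|\ga^{-1}\|)^{-s}<\infty\Big\}.$$
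This is the least $s\geq 0$ with $\psi_\Ga\le s\rho$ on $\fa^+$ (\cite[Lem.~III.1.3]{Q1}, \cite[Sec.~2]{KMO}). Lattices have $\delta_\Ga=2$. If $\Ga$ has infinite covolume, then
\begin{equation}\label{T}
\delta_\Ga\le\tfrac32
\end{equation}
by quantitative property (T) (\cite{Q2}, \cite{Oh2}, \cite[Thm.~7.1]{LO}). This is the higher rank form of Corlette's gap theorem \cite{Co}.

Equality holds in \eqref{T} for $\SL(2,\Z)\ltimes\Z^2$. Indeed, there are $\gg T^2$ matrices $h\in\SL(2,\Z)$ with $\|h\|\le T$, and for each of them Minkowski's theorem gives $\gg T$ vectors $u\in\Z^2$ with $|u|,|h^{-1}u|\le T$. This example is not Zariski dense. However, Fr\k{a}czyk and Oh \cite{FO} proved that in $\SO(n,2)$, $n\ge3$, Zariski dense subgroups come arbitrarily close to the property (T) bound. They asked whether Zariski density improves the bound in other groups, such as $\SL(n,\R)$. Our main result gives the answer for $n=3$.

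\begin{theorem}[Gap theorem]\label{main}
There exists $\e>0$ such that every Zariski dense discrete subgroup $\Ga<\SL(3,\R)$ of infinite covolume satisfies
$$\psi_\Ga(v)\le\left(\tfrac32-\e\right)\rho(v)\quad\text{for all }v\in\fa^+.$$
\end{theorem}

We fix such an $\e\le\frac12$. Without Zariski density, we obtain a description of all groups whose growth is close to the bound \eqref{T}.

\begin{theorem}\label{rigid}
Let $\Ga<\SL(3,\R)$ be a discrete subgroup with $\delta_\Ga>\frac32-\e$. Then one of the following holds:
\begin{enumerate}
\item $\Ga$ is a lattice;
\item $\Ga$ is contained in a maximal parabolic subgroup and meets its unipotent radical $\R^2$ in a lattice.
\end{enumerate}
\end{theorem}

\begin{rmk}
The proof uses compactness. It gives no numerical value for $\e$, and we do not determine the optimal one.
\end{rmk}

\subsection*{Spectral gap}
Let $\lambda_0(\Ga)$ be the bottom of the $L^2$-spectrum of $-\Delta$ on $\Ga\ba X$. By Wolf--Zhang \cite{WZ} and Lutsko--Weich--Wolf \cite{LWW},
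\begin{equation}\label{spec}
\lambda_0(\Ga)\ge2-2\max(0,\delta_\Ga-1)^2 .
\end{equation}
Moreover, for $p\ge2$, the representation $L^2(\Ga\ba G)$ is almost $L^p$ if and only if $\delta_\Ga\le2-2/p$ (\cite{LWW}; see also the results of Benoist--Liang recalled in \cite[Sec.~3]{Sk}). So property (T) gives $\lambda_0\ge\frac32$ and $p=4$, and Theorem \ref{main} gives the following.

\begin{cor}
For every Zariski dense discrete subgroup $\Ga<G$ of infinite covolume, $\lambda_0(\Ga)\ge\frac32+\e$, and $L^2(\Ga\ba G)$ is almost $L^p$ for $p=4/(1+2\e)$.
\end{cor}

\subsection*{Anosov subgroups}
Kim, Minsky and Oh \cite{KMO} bounded $\psi_\Ga$ by a tent function built from the critical exponents of the simple roots. They conjectured that $\psi_\Ga\le\rho$ for Borel Anosov subgroups in higher rank. This was proved in \cite{LWW}, and extended by Wolf \cite{Wo}, when the root system is not of type $A_2$. These arguments need two simple roots which are not exchanged by the opposition involution, so they do not apply to $\SL(3,\R)$. An Anosov subgroup of $G$ is not a lattice and contains no $\Z^2$. Hence Theorem \ref{rigid} gives the following bound, which is weaker than the conjectured one.

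\begin{cor}
Every Anosov subgroup $\Ga<\SL(3,\R)$ satisfies $\psi_\Ga\le(\frac32-\e)\rho$.
\end{cor}

\subsection*{On the proofs}
Suppose that Zariski dense non-lattices have $\delta_\Ga\to\frac32$. We show that their approximate base eigenfunctions are controlled in $L^p$ for $p=2+\eta$ with $\eta$ small. This uses the arithmeticity theorem of Oh \cite{Oh1} and Benoist--Miquel \cite{BM}, and it fails for $\SL(2,\Z)\ltimes\Z^2$. In the limit we obtain a random $\frac32\rho$-conformal measure on the flag variety, whose law is invariant of degree $p$ (Definition \ref{inv}).

The main work is to show that no such law exists when $\eta$ is small. With probability $1-O(\eta)$, the random measure is close to one of two models, which come from the two maximal parabolic subgroups. The weight $p>2$ forces transitions between the two models with frequency of order $\eta$. On the other hand, both models solve a second order equation, and this equation fails only with probability $O(\eta^2)$. Letting $\eta\to0$, we find an exact solution which makes a transition. A Liouville theorem on the Heisenberg group rules this out.

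Several ingredients are borrowed. The relation between square-integrable base eigenfunctions and Bowen--Margulis--Sullivan measures in higher rank was used by Edwards--Fr\k{a}czyk--Lee--Oh \cite{EFLO}. Passing to a random limit object is in the spirit of Benjamini--Schramm convergence. Proposition \ref{conc} contains an integrated form of the Cheng--Yau gradient estimate \cite{CY}. The equation in Section \ref{s3} is the Heisenberg ultrahyperbolic equation studied by Kable \cite{Ka}. We also use Patterson's construction, Hopf's argument, and the weighted estimates of Agmon and Davies.

\subsection*{Organization}
Section \ref{s2} introduces random conformal measures and proves the two probability estimates. Section \ref{s3} contains the Liouville theorem. The non-existence result, Theorem \ref{none}, is proved in Section \ref{s4}. Section \ref{s5} treats the thin part of $\Ga\ba X$, and Section \ref{s6} proves Theorems \ref{main} and \ref{rigid}.

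\section{Random conformal measures}\label{s2}

We write a point of the flag variety $\F$ as a pair $\zeta=(\xi,\omega)$ of orthogonal unit vectors in $\R^3$, each defined up to sign. The flag $g\zeta$ is obtained by normalizing $(g\xi,g^{-T}\omega)$. With $e_1,e_2,e_3$ the standard basis, put
$$\zeta^+=(e_1,e_3),\qquad\zeta^-=(e_3,e_1),\qquad v_0=\diag(1,0,-1).$$
The kernel
$$P(g,\zeta)=\big(|g^{-1}\xi|\,|g^T\omega|\big)^{-3/2}$$
satisfies $P(gh,\zeta)=P(g,\zeta)P(h,g^{-1}\zeta)$. For a non-zero finite positive measure $\nu$ on $\F$, set
$$\nu^g=(g^{-1})_*\big(P(g,\cdot)\nu\big),\qquad\phi_\nu(g)=\nu^g(\F),\qquad\nu g=\nu^g/\phi_\nu(g).$$
Then $(\nu^g)^h=\nu^{gh}$, and $\phi_\nu$ is a positive function on $X$. The map $(\nu,g)\mapsto\nu g$ is a continuous right action on the compact space $\cP$ of probability measures on $\F$.

\begin{Def}\label{inv}
A Borel measure $m$ on $\cP$ is \emph{invariant of degree $p$} if
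\begin{equation}\label{deg}
\int\phi_\nu(g)^pF(\nu g)\,dm(\nu)=\int F\,dm
\end{equation}
for all $g\in G$ and all Borel functions $F\ge0$. Equivalently, $\int F(\nu^g)\,dm=\int F(\nu)\,dm$ whenever $F\ge0$ is homogeneous of degree $p$.
\end{Def}

\begin{theorem}\label{none}
There exists $\eta_0>0$ such that, for $0<\eta<\eta_0$, no probability measure on $\cP$ is invariant of degree $2+\eta$.
\end{theorem}

We identify each tangent space of $X$ with $\fp$, uniquely up to $K$. All $K$-equivariant operations on $\fp$ are then parallel. One of them is the product $B\circ B'$, the traceless part of $\frac12(BB'+B'B)$. The form $\langle B\circ B',B''\rangle$ is symmetric in its three arguments. For a vector field $Y$, put $\cB Y=\sum_iB_i\circ\nabla_{B_i}Y$, where $(B_i)$ is an orthonormal basis. Then
\begin{equation}\label{prod}
\op{div}(Y\circ Y')=\langle\cB Y,Y'\rangle+\langle Y,\cB Y'\rangle .
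\end{equation}
For $\phi=\phi_\nu$ define
$$V=\nabla\log\phi,\qquad S=\nabla V,\qquad E=\phi^{-1}\cB\nabla\phi,\qquad r=|V|^2,\qquad q=r-\tfrac32 .$$
Evaluating at $o$, we also view these as continuous functions on $\cP$. Their values at $go$ are their values for $\nu g$. In particular, they and their covariant derivatives are bounded by absolute constants. Finally, put
$$M_1=\int\xi\xi^Td\nu,\qquad M_2=\int\omega\omega^Td\nu,$$
and let $\sd(\nu)\ge0$ be the smallest of the six eigenvalues of $M_1$ and $M_2$.

\begin{lemma}\label{basic}
We have $\Delta\phi=-\frac32\phi$ and $\cB(\phi E)=0$. For $\nu\in\cP$,
\begin{equation}\label{mom}
3M_1=I+V+E,\qquad3M_2=I-V+E .
\end{equation}
\end{lemma}

\begin{proof}
By linearity and $K$-equivariance, we may assume that $\nu$ is the Dirac mass at $\zeta^+$. Then $\phi(n\exp(v)o)=e^{\frac32\rho(v)}$ for $n$ upper unipotent. For $H\in\fa$, let $\tilde H$ be the gradient of $n\exp(v)o\mapsto\langle H,v\rangle$. Its covariant derivative vanishes on $\fa$. For $i<j$, it multiplies $B_{ij}=(e_ie_j^T+e_je_i^T)/\sqrt2$ by $-(H_i-H_j)$. We have $V=\frac32\tilde v_0$, so $\Delta\phi/\phi=\frac92-6$. Moreover, $\cB(\phi\tilde H)=\phi\tilde H'$, where
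$$H'=\tfrac32v_0\circ H-\sum_{i<j}(H_i-H_j)B_{ij}\circ B_{ij}.$$
For $H=\frac32v_0$ this gives $E=\diag(\frac12,-1,\frac12)$, which proves \eqref{mom}. For $H=\diag(\frac12,-1,\frac12)$ it gives $H'=0$.
\end{proof}

We write $m[F]=\int F\,dm$. The implied constants in the next statement are absolute.

\begin{prop}\label{conc}
Let $m$ be a probability measure which is invariant of degree $2+\eta$, where $0<\eta\le1$. Then
$$m\big[|E|^2\big]=O(\eta^2)\qquad\text{and}\qquad m\big[|q|+\sd\big]=O(\eta).$$
\end{prop}

\begin{proof}
Let $Y$ be a vector field which is a smooth equivariant function of $V,S,E$, and put $\Div Y=\phi^{-2}\op{div}(\phi^2Y)$. Apply \eqref{deg} to $F=\langle Y,B_i\rangle$ and $g=\exp(tB_i)$, differentiate at $t=0$, and sum over $i$. We get
\begin{equation}\label{parts}
m[\Div Y]=-\eta\,m[\langle Y,V\rangle].
\end{equation}

\emph{Step 1.} By \eqref{prod} and Lemma \ref{basic}, $\Div(V\circ E)=|E|^2$. Hence $m[|E|^2]\le C\eta\,m[|E|]$. This proves the first estimate, and also $m[|E|]=O(\eta)$.

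\emph{Step 2.} Let $JB=[V,[V,B]]=-R(B,V)V$. The eigenvalues of $J$ are $0,0$ and the squares of the three differences of the eigenvalues of $V$. Thus $JV=0$, $\op{Ric}(V,V)=-3r$ and $|J|^2=\frac92r^2$. Since $\tr S=-\frac32-r$ and $\nabla r=2SV$, Bochner's formula gives
$$\Div V=q,\qquad\Div(SV)=|S|^2-3r .$$
Polarizing the identity $\tr B^4=\frac12|B|^4$ on $\fp$, we find
$$\langle JB,B\rangle=6\langle V\circ V,B\circ B\rangle+r|B|^2-2\langle V,B\rangle^2 .$$
Contracting this with $\nabla^2\phi/\phi=S+V\otimes V$ gives
$$\langle S,J\rangle=6\langle V\circ V,E\rangle-\tfrac32r-2\langle SV,V\rangle-2r^2 .$$
Therefore, with $Z=S+\frac23J$,
$$\Div(SV)=|Z|^2+\tfrac23rq+\tfrac83\langle SV,V\rangle-8\langle V\circ V,E\rangle .$$
If $a(r)$ and $b(r)$ are smooth functions with $b'=-\frac43a$, it follows that
\begin{equation}\label{boch}
\Div(aSV+bV)=a|Z|^2+2a'|SV|^2+\big(\tfrac23ra+b\big)q-8a\langle V\circ V,E\rangle .
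\end{equation}
Let $\theta:\R\to[0,1]$ be smooth, non-decreasing, and zero for $r\le\frac32$. Take $a=r\theta$ and $b=-\frac43\int_0^ra$. Then $b\ge-\frac23\theta\cdot(r^2-\frac94)$, so $\frac23ra+b\ge\frac32\theta$. By \eqref{parts} and \eqref{boch}, $m[\theta q]=O(\eta)$ uniformly in $\theta$. Hence $m[\max(q,0)]=O(\eta)$. Since $m[q]=-\eta\,m[r]$, we get $m[|q|]=O(\eta)$. Taking $a=1$ in \eqref{boch} now gives $m[|Z|^2]=O(\eta)$.

\emph{Step 3.} Let $T=\frac49J^2-J$. The Riccati identity reads $\nabla(SV)=\nabla_VS+S^2-J$. We have $\nabla_VV=SV=ZV$, so $\nabla_VJ=O(|Z|)$. Therefore
$$T=\nabla(ZV)-\nabla_VZ+O(|Z|).$$
In $\nabla_BV=ZB-\frac23[V,[V,B]]$, the second term is an infinitesimal conjugation of $V$ by a skew-symmetric matrix. Since $T$ is a $K$-equivariant polynomial in $V$, we get $|\nabla T|=O(|T|+|Z|)$. Consequently $Y=TZV-\langle T,Z\rangle V$ satisfies
$$|Y|=O(|T||Z|),\qquad\Div Y=|T|^2+O(|T||Z|+|Z|^2).$$
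By \eqref{parts} and the Cauchy--Schwarz inequality, $m[|T|^2]=O(\eta)$.

\emph{Step 4.} Let $0\le\alpha\le\beta\le\alpha+\beta$ be the differences of the eigenvalues of $V$. Their squares add up to $3r$. For each of them, say $c$, the number $c^2(\frac49c^2-1)$ is an eigenvalue of $T$. If $|q|\le1$, then $\beta$ is bounded below, so both $\beta$ and $\alpha+\beta$ equal $\frac32+O(|T|)$. Hence $\alpha^2=O(|T|^2+|q|)$ in all cases. The operator norm of $V$ satisfies $3(1-\|V\|^2)=\alpha^2-2q$. By \eqref{mom},
$$3\sd\le1-\|V\|+|E|\le C(|T|^2+|q|+|E|).$$
Thus $m[\sd]=O(\eta)$.
\end{proof}

\section{A Liouville theorem on the Heisenberg group}\label{s3}

Let $N$ be the lower unipotent group, with coordinates
$$n=(x,y,z)=\begin{pmatrix}1&0&0\\x&1&0\\z&y&1\end{pmatrix}.$$
It fixes $\zeta^-$, and $n\mapsto n\zeta^+$ identifies it with the open set $\{\xi_1\omega_3\ne0\}\subset\F$. The flag $n\zeta^+$ is represented by the vectors $(1,x,z)$ and $(xy-z,-y,1)$. To $\nu$ we associate the Radon measure
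$$d\bar\nu(n)=P(n,n\zeta^+)\,d\nu(n\zeta^+)$$
on $N$. By the cocycle identity, for $n\in N$, $a\in A$ and $\Omega\subset N$,
\begin{equation}\label{trans}
\overline{\nu^{na}}(\Omega)=e^{\frac32\rho(\log a)}\,\bar\nu(na\Omega a^{-1}).
\end{equation}
Put
$$\cL=2\partial_x\partial_y+(2y\partial_y+1)\partial_z .$$

\begin{lemma}\label{pde}
If $E(\nu g)=0$ for all $g\in G$, then $\bar\nu[\cL f]=0$ for all $f\in C_c^\infty(N)$.
\end{lemma}

\begin{proof}
Consider the cone of pairs $(\xi,\omega)$ of non-zero orthogonal vectors. Extend functions on $\F$ to this cone so that they are even and homogeneous of degree $-\frac32$ in each variable. Then $\nu^g[F]=\nu[F\circ g^{-1}]$. Let $\mathcal V$ be the space of smooth functions on the cone which are odd and homogeneous of degree $-\frac12$ in each variable.

Let $\Box=\sum_i\partial_{\xi_i}\partial_{\omega_i}$. If $H$ has bidegree $(-\frac32,-\frac32)$, Euler's identity gives $\Box(\langle\xi,\omega\rangle H)=\langle\xi,\omega\rangle\Box H$. So $\Box$, applied to any local homogeneous extension, defines a continuous $G$-equivariant map $\mathcal V\to C^\infty(\F)$.

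For $\Psi=\xi_1\omega_3(|\xi||\omega|)^{-3/2}\in\mathcal V$, we have $\Box\Psi=-\frac32(\xi_1\xi_3+\omega_1\omega_3)$ on unit vectors. By \eqref{mom}, $\nu[\Box\Psi]=-E_{13}$. Thus $\nu\circ\Box$ annihilates all $G$-translates of $\Psi$.

These translates span a dense subspace of $\mathcal V$. To see this, view $\mathcal V\subset C^\infty(K)$ through $k\mapsto(ke_1,ke_3)$, and put $b_s=\exp(sv_0)$. On $K$ we have $\Psi\circ b_s^{-1}=e^{-2s}\xi_1\omega_3P(b_s,\cdot)$. Since $\frac12\rho$ is regular and dominant, the Poisson kernel $P(b_s,\cdot)$, normalized to have integral one on $\F$, converges to the Dirac mass at $\zeta^+$ as $s\to\infty$. Hence, for $F\in\mathcal V$, suitable multiples of $\int_KF(k)\,\Psi\circ(kb_s)^{-1}dk$ converge to $F$ in $C^\infty(K)$.

So $\nu[\Box F]=0$ for all $F\in\mathcal V$. Take
$$F=\xi_1\omega_3|\xi_1\omega_3|^{-3/2}f(\xi_2/\xi_1,-\omega_2/\omega_3,\xi_3/\xi_1).$$
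At $\xi_1=\omega_3=1$ we have $\Box F=-\frac12\cL f$. Hence $0=\nu[\Box F]=-\frac12\bar\nu[\cL f]$.
\end{proof}

Let $a_t=\exp(t\diag(\frac13,-\frac23,\frac13))$, and note that $\rho(\log a_t)=0$. For $n=(x,y,z)$, let $D_t(n)=na_t[-1,1]^3a_{-t}$, that is,
$$D_t(n)=\{|x'-x|\le e^{-t},\ |y'-y|\le e^t,\ |z'-z-y(x'-x)|\le1\}.$$
By \eqref{trans}, there is an absolute constant $C$ with
\begin{equation}\label{shadow}
\bar\nu(D_t(n))\le C\phi_\nu(na_t).
\end{equation}

\begin{prop}\label{liou}
Let $\lambda$ be a positive Radon measure on $N$ with $\lambda[\cL f]=0$ for all $f\in C_c^\infty(N)$. Suppose that, for some $C_0<\infty$ and for $\lambda$-almost every $n$,
$$\limsup_{|t|\to\infty}e^{|t|}\lambda(D_t(n))<C_0 .$$
Then $\lambda=0$.
\end{prop}

\begin{proof}
We first show that, for all intervals $I,I'$ of length $\frac12$,
\begin{equation}\label{bdd}
\lambda(I\times\R\times I')\le C_0 .
\end{equation}
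Let $\Omega_k$ be the set of $n\in I\times[-k,k]\times I'$ such that $\lambda(D_t(n))\le C_0e^{-t}$ for all integers $t\ge k$. Take such a $t$ with $e^t\ge2k$, and cut $I$ into at most $e^t$ intervals of length at most $e^{-t}$. This cuts $\Omega_k$ into slices, and each slice is contained in $D_t(n)$ for any of its points $n$. So $\lambda(\Omega_k)\le C_0$. Letting $k\to\infty$ gives \eqref{bdd}.

Multiply by cutoffs $\kappa(x/R)\kappa(y/R)\kappa(z/R)$ and let $R\to\infty$. By \eqref{bdd} and dominated convergence, the identity $\lambda[\cL f]=0$ extends to every smooth $f$ such that $f$, $\partial_yf$, $y\partial_yf$ and their first derivatives in $x$ and $z$ are $O((1+|x|+|z|)^{-3})$, uniformly in $y$.

For $h\in C_c^\infty(\R)$ and $\tau\in\R$, put
$$u_\tau(y)=\frac12\int_0^1s^{-1/2}h\big(sy+(s-1)\tau\big)\,ds .$$
Integration by parts gives $2(y+\tau)u_\tau'+u_\tau=h$. So $u_\tau$, $u_\tau'$, $yu_\tau'$ and their derivatives in $\tau$ are bounded, uniformly in $y$ and locally uniformly in $\tau$. Let $\Psi(x,z)=\iint\hat\Psi(k,l)e^{i(kx+lz)}dk\,dl$, where $\hat\Psi$ is smooth and compactly supported in $\{l\ne0\}$. Then
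$$f=\iint\hat\Psi(k,l)\,e^{i(kx+lz)}\,\frac{u_{k/l}(y)}{il}\,dk\,dl$$
has the required decay, and $\cL f=\Psi(x,z)h(y)$. Hence $\lambda[\Psi h]=0$.

Thus the projection of $h\lambda$ to the $(x,z)$-plane has Fourier transform supported in $\{l=0\}$. Its convolution with a test function is a polynomial in $z$, and it is bounded by \eqref{bdd}. So it is independent of $z$. We conclude that $\partial_z\lambda=0$, and the equation becomes $\partial_x\partial_y\lambda=0$.

For $\Psi\in C_c^\infty(\R^2)$, the signed measure $h\mapsto\lambda[h\,\partial_x\Psi]$ on $\R$ is now translation invariant. It is finite by \eqref{bdd}, so it vanishes. Therefore $\lambda=dx\,d\lambda'(y)\,dz$ for a measure $\lambda'$ on $\R$. Finally,
$$\lambda(D_{-t}(n))=4e^t\lambda'\big([y-e^{-t},y+e^{-t}]\big).$$
The hypothesis gives $\lambda'([y-s,y+s])=O(s^2)$ as $s\to0$, for $\lambda'$-almost every $y$. This forces $\lambda'=0$.
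\end{proof}

\section{Proof of Theorem \ref{none}}\label{s4}

We use the following closed subsets of $\cP$:
\begin{align*}
\mathcal S&=\{\nu:E(\nu g)=0\text{ for all }g\in G\},\\
\cP_1&=\{\nu:E(\nu)=0,\ q(\nu)=\sd(\nu)=0\},\\
\cP_0&=\{\nu:\nu g\in\cP_1\text{ for all }g\in G\}.
\end{align*}
The sets $\mathcal S$ and $\cP_0$ are $G$-invariant. By \eqref{mom}, on $\cP_1$ the eigenvalues of $V$ are $\pm(\frac12,\frac12,-1)$. Define the slope
$$\sigma(\nu)=\frac{d}{dt}\Big|_{t=0}\log\phi_\nu(a_t)=-V_{22},$$
and the disjoint compact $A$-invariant sets
$$\cP_\pm=\{\nu\in\cP_0:\sigma(\nu a)=\pm1\text{ for all }a\in A\}.$$
On $\cP_\pm$ we have $V=\pm\diag(\frac12,-1,\frac12)$. So, with $b_s=\exp(sv_0)$ as before,
\begin{equation}\label{flat}
\phi_\nu(a_tb_s)=e^{\pm t}\qquad\text{for }\nu\in\cP_\pm .
\end{equation}

\subsection*{Bowen--Margulis--Sullivan measures}
The map $g\mapsto(g\zeta^+,g\zeta^-)$ identifies the quotient of $G$ by the diagonal subgroup with the set of transverse pairs of flags. Let $da$ be Haar measure along its fibers, and define a Radon measure on $G$ by
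$$d\beta_\nu(g)=P(g,g\zeta^+)P(g,g\zeta^-)\,d\nu(g\zeta^+)\,d\nu(g\zeta^-)\,da .$$
It is quadratic and continuous in $\nu$, it is right $A$-invariant, and $\beta_{\nu^g}=(g^{-1})_*\beta_\nu$. Its conditional measure on a coset $gN$ is proportional to $\overline{\nu^g}$.

Let $m$ be a Radon measure on a $G$-invariant open subset of $\cP$, invariant of degree $2+\eta$ with $\eta\ge0$. Choose $w\in C_c(G)$ with $w\ge0$ and $\int w\,dg=1$. Define a Radon measure $\hat m$ on the same open set by
\begin{equation}\label{palm}
\hat m[F]=\iint w(g)\,\phi_\nu(g)^\eta F(\nu g)\,d\beta_\nu(g)\,dm(\nu).
\end{equation}
The inner integral is homogeneous of degree $2+\eta$ in $\nu$. So, for fixed $F$, the right side is a left-invariant functional of $w$, and therefore a multiple of Haar measure. Hence $\hat m$ does not depend on $w$. Replacing $w$ by a right translate, we obtain
\begin{equation}\label{Ainv}
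\hat m\big[\phi_\nu(a)^\eta F(\nu a)\big]=\hat m[F]\qquad\text{for }a\in A .
\end{equation}

\begin{lemma}\label{slope}
There are $c,C>0$ such that, if $\eta>0$ is small enough and $m$ is a probability measure invariant of degree $2+\eta$, then
$$c\le\hat m(\cP)\le C\qquad\text{and}\qquad\hat m\big[\,|1-|\sigma||\,\big]\le C\eta .$$
\end{lemma}

\begin{proof}
The upper bound for the mass is clear. Let $\nu\in\cP_1$. Up to $K$, and up to exchanging $\xi$ and $\omega$, we have $M_1=\diag(\frac12,\frac12,0)$ and $M_2=\diag(\frac16,\frac16,\frac23)$. So the support of $\nu$ contains two flags $(\xi,\omega)$ and $(\xi',\omega')$ such that $\xi,\xi'\in e_3^\perp$ and the projections of $\omega,\omega'$ to $e_3^\perp$ are linearly independent. These flags are transverse, so $\beta_\nu\ne0$. By compactness, we can choose $w$ so that $\beta_\nu[w]$ is bounded below on a neighborhood of $\cP_1$. This neighborhood has $m$-measure $1-O(\eta)$ by Proposition \ref{conc}. The lower bound for the mass follows.

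Now fix $\nu\in\cP$, and suppose that $\sd(\nu)=\int\langle\xi,u\rangle^2d\nu$ for a unit vector $u$; the case of $M_2$ is symmetric. For $g\in\op{supp}w$, put $c_i=\langle u,ge_i\rangle$, so that $u=\sum c_ig^{-T}e_i$. The number $\sum c_i^2$ is bounded below. Hence
$$(M_1)_{22}(\nu g)\le C\int\langle\xi,g^{-T}e_2\rangle^2d\nu\le C'\big(\sd(\nu)+c_1^2+c_3^2\big).$$
The vectors $ge_1$ and $ge_3$ are proportional to the first components of $g\zeta^+$ and $g\zeta^-$. So $\int w\,(c_1^2+c_3^2)\,d\beta_\nu=O(\sd(\nu))$. By \eqref{mom}, $|1-|\sigma||\le3(M_1)_{22}+|E|$. Therefore
$$\hat m\big[\,|1-|\sigma||\,\big]\le C\,m\Big[\sd(\nu)+\sup_{g\in\op{supp}w}|E(\nu g)|\Big].$$
The entries of $g\mapsto\phi_\nu(g)E(\nu g)$ are matrix coefficients of a fixed principal series, of a fixed right $K$-type. They are eigenfunctions of the Casimir operators of $G$ and $K$, so they solve a fixed elliptic equation on $G$. By interior estimates, the supremum is at most $C(\int_\Omega|E(\nu g)|^2dg)^{1/2}$ for a fixed compact set $\Omega\subset G$. Proposition \ref{conc} and \eqref{deg} complete the proof.
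\end{proof}

\subsection*{The limit $\eta\to0$}
Suppose that Theorem \ref{none} fails. Let $m_j$ be probability measures invariant of degree $2+\eta_j$, with $\eta_j>0$ and $\eta_j\to0$. Put $\mathcal U=\cP-(\cP_+\cup\cP_-)$.

A compact subset of $\cP-\cP_0$ is covered by finitely many sets of the form $\{(|E|+|q|+\sd)(\nu g)>c\}$ with $c>0$. By Proposition \ref{conc}, its $m_j$-measure is $O(\eta_j)$, and by \eqref{palm} so is its $\hat m_j$-measure. A compact subset of $\mathcal U$ is covered by one such compact set and finitely many sets $\{|1-|\sigma(\nu a)||>c\}$. By Lemma \ref{slope} and \eqref{Ainv}, its $\hat m_j$-measure is $O(\eta_j)$. After passing to a subsequence, we have limits of Radon measures
$$m_j/\eta_j\to\mathbf m\ \text{ on }\cP-\cP_0,\qquad\hat m_j/\eta_j\to\mathbf q\ \text{ on }\mathcal U .$$
The measure $\mathbf m$ is invariant of degree $2$. The measure $\mathbf q$ is $A$-invariant, it agrees with $\hat{\mathbf m}$ on $\cP-\cP_0$, and
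\begin{equation}\label{fin}
\mathbf q\big[\,|1-|\sigma||\,\big]<\infty .
\end{equation}
By the first estimate of Proposition \ref{conc}, compact subsets of $\cP-\mathcal S$ have $m_j$-measure $O(\eta_j^2)$. Hence $\mathbf m$ and $\hat{\mathbf m}$ are supported on $\mathcal S$.

Let $\cW$ be the set of $\nu\in\mathcal U$ such that $\nu a_t$ approaches $\cP_\mp$ as $t\to\pm\infty$, and such that the two limits
$$\varrho_\pm(\nu)=\lim_{t\to\pm\infty}e^{|t|}\phi_\nu(a_t)$$
exist in $(0,\infty)$. We extend $\varrho_\pm$ homogeneously to positive multiples of elements of $\cW$, and by $\infty$ to all other measures. By \eqref{flat}, $\phi_\nu(a_tb_s)/\phi_\nu(a_t)\to1$ as $|t|\to\infty$ for $\nu\in\cW$. So $\cW$ is $A$-invariant, and
\begin{equation}\label{rho}
\varrho_\pm(\nu^{b_s})=\varrho_\pm(\nu),\qquad\varrho_\pm(\nu^{a_t})=e^{\mp t}\varrho_\pm(\nu).
\end{equation}
On a $G$-orbit in $\cP_0$, the sign of $\det V$ is constant, so $\sigma$ stays in $[-\frac12,1]$ or stays in $[-1,\frac12]$. Hence $\cW\cap\cP_0=\emptyset$, and $\mathbf q=\hat{\mathbf m}$ on $\cW$. By \eqref{rho}, the set
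$$\cW_1=\{\nu\in\cW:1\le\varrho_+(\nu)/\varrho_-(\nu)<e^2\}$$
is $b_s$-invariant and is a fundamental domain for $a_1$ on $\cW$.

\begin{lemma}\label{flux}
We have $0<\mathbf q(\cW_1)<\infty$.
\end{lemma}

\begin{proof}
Choose $\chi\in C(\cP)$ equal to $\pm1$ near $\cP_\pm$. The function $F(\nu)=\chi(\nu a_1)-\chi(\nu)$ is supported in a compact set $\Omega\subset\mathcal U$. Every $a_1$-orbit in $\cW$ meets $\Omega$, so $\mathbf q(\cW_1)\le\mathbf q(\Omega)<\infty$.

By \eqref{Ainv},
$$\eta_j^{-1}\hat m_j[F]=-\hat m_j\big[\chi(\nu a_1)\log\phi_\nu(a_1)\big]+O(\eta_j).$$
The integrand on the right is continuous. By \eqref{flat} it equals $1$ on $\cP_+\cup\cP_-$, where the measures $\hat m_j$ concentrate. Lemma \ref{slope} therefore gives $\mathbf q[F]\le-c<0$.

Consider the Hopf decomposition of $(\mathcal U,\mathbf q)$ under $a_1$. On the conservative part, let $R$ be the first return map to $\Omega$. It preserves a finite measure, and $F=\chi\circ R-\chi$ on $\Omega$. So this part contributes zero to $\mathbf q[F]$.

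Almost every dissipative orbit visits each compact subset of $\mathcal U$ finitely often. Thus, in each time direction, $\chi$ is eventually constant along the orbit, and the orbit approaches one of $\cP_+,\cP_-$. The sum of $F$ over the orbit is negative only if the orbit goes from $\cP_+$ to $\cP_-$. Such orbits therefore have positive measure. By \eqref{fin}, almost all of them satisfy $\int_\R|1-|\sigma(\nu a_t)||\,dt<\infty$, and so lie in $\cW$.
\end{proof}

\begin{lemma}\label{hopf}
For $\mathbf q$-almost every $\nu\in\cW_1$, we have $\bar\nu\ne0$, and $\varrho_\pm(\nu^n)\le2\varrho_\pm(\nu)$ for $\bar\nu$-almost every $n\in N$.
\end{lemma}

\begin{proof}
Fix a left-invariant metric on $N$ whose balls $B_R$ about the identity satisfy $b_sB_Rb_{-s}=B_{e^{-s}R}$. By \eqref{palm}, the identity lies in the support of $\bar\nu$ for almost every $\nu$. Let $\Phi_R(\nu)$ be the $\bar\nu$-proportion of those $n\in B_R$ for which one of the two inequalities fails. By \eqref{trans} and \eqref{rho}, $\Phi_R(\nu b_s)=\Phi_{e^{-s}R}(\nu)$. So $\int_{\cW_1}\Phi_R\,d\mathbf q$ does not depend on $R$. It suffices to show that it tends to zero as $R\to0$.

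Let $\lambda$ be any Radon measure on $N$. The operators of $\lambda$-averaging over the balls $nB_R$ are uniformly bounded on $L^1(\lambda)$, because a ball of radius $R$ is covered by boundedly many balls of radius $R/2$. By density of continuous functions, they converge strongly to the identity as $R\to0$.

Apply this with $\lambda=\overline{\nu^g}$ to the indicator functions of the bounded parts of the sets
$$\{n:2^i\le\varrho_+(\nu^{gn})<2^{i+1},\ 2^k\le\varrho_-(\nu^{gn})<2^{k+1}\},\qquad i,k\in\Z .$$
We find that $n\mapsto(1_{\cW_1}\Phi_R)(\nu gn)$ tends to zero locally in $\overline{\nu^g}$-measure. Now use \eqref{palm} for $\mathbf m$, and disintegrate $\beta_\nu$ along the cosets $gN$. Since $\mathbf q(\cW_1)<\infty$, dominated convergence gives the claim.
\end{proof}

\subsection*{End of the proof}
By Lemmas \ref{flux} and \ref{hopf}, there exists $\nu\in\mathcal S\cap\cW_1$ satisfying the conclusion of Lemma \ref{hopf}. By Lemma \ref{pde}, $\bar\nu[\cL f]=0$ for all $f\in C_c^\infty(N)$. By \eqref{shadow},
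$$\limsup_{t\to\pm\infty}e^{|t|}\bar\nu(D_t(n))\le2C\varrho_\pm(\nu)$$
for $\bar\nu$-almost every $n$. Proposition \ref{liou} gives $\bar\nu=0$. This contradiction proves Theorem \ref{none}.\qed

\section{The thin part}\label{s5}

\begin{lemma}\label{nondense}
Let $\La<G$ be a discrete subgroup which is not Zariski dense. Then either $\delta_\La\le1$, or $\La$ lies in a maximal parabolic subgroup and meets its unipotent radical in a lattice.
\end{lemma}

\begin{proof}
Let $H$ be the identity component of the Zariski closure of $\La$. If $H$ is amenable, then $L^2(\La\ba G)$ is tempered, so $\delta_\La\le1$ by \cite{LWW}. If $H$ is non-amenable and irreducible, it is conjugate to $\SO^\circ(2,1)$, and $\delta_\La\le\frac12$.

In the remaining case, $H$ is reducible and contains a conjugate of the block subgroup $\SL(2,\R)$. It preserves at most one line and at most one plane, so $\La$ preserves a line or a plane. After applying an automorphism of $G$, we may assume that $\La<LU$, where $L\cong\op{GL}(2,\R)$ is the block diagonal subgroup and $U\cong\R^2$. Since $\La$ acts irreducibly on $U$, the group $\La\cap U$ is a lattice in $U$ or is trivial.

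Suppose that it is trivial. By Auslander's theorem \cite[Thm.~8.24]{Ra}, the closure of the image of $\La$ in $\op{PGL}(2,\R)$ has solvable identity component. This image is Zariski dense, so it is discrete. The kernel $\La_1$ satisfies $[\La,\La_1]\subset\La\cap U=\{e\}$. So $\La_1$ centralizes $H$, and lies in the center of a Levi subgroup of $LU$. It follows that the projection $\La\to L$ is injective with discrete image. This projection does not increase $\|\ga^{\pm1}\|$. Hence, for $s>1$,
$$\sum_{\ga\in\La}(\|\ga\|\|\ga^{-1}\|)^{-s}\ll\int_L(\|l\|\|l^{-1}\|)^{-s}dl\ll\int_0^\infty\!\!\int_\R e^{2r-s\max(2r,\,r+3|t|)}\,dt\,dr<\infty .\qedhere$$
\end{proof}

We use the following theorem (\cite{Oh1}, \cite{BM}): \emph{a Zariski dense discrete subgroup of $G$ which contains a lattice of the unipotent radical of a proper parabolic subgroup is a lattice in $G$.}

For the rest of this section, $\Ga$ is Zariski dense, discrete and of infinite covolume. By \eqref{T} and \eqref{spec}, $\lambda_0(\Ga)\ge\frac32$. By the theorem just quoted and Lemma \ref{nondense},
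\begin{equation}\label{sub}
\lambda_0(\La)\ge2\quad\text{for every }\La<\Ga\text{ which is not Zariski dense.}
\end{equation}
Integrals and norms of $\Ga$-invariant functions are taken on $\Ga\ba G$. Define the $\Ga$-invariant, $2$-Lipschitz function
$$\tau(go)=\max\Big(0,\ \max_{\ga\ne e}\big(-\log\|g^{-1}\ga g-I\|\big)\Big).$$

\begin{lemma}\label{thin}
For every $\kappa>0$, there is $t_1$ such that every $F\in H^1(\Ga\ba X)$ satisfies
$$\int|\nabla F|^2\ge\left(\tfrac32-\kappa\right)\int F^2+\frac12\int_{\{\tau\ge t_1\}}F^2 .$$
\end{lemma}

\begin{proof}
For $x=go$, let $\cA(x,t)$ be the linear span of the matrices $\ga\in\Ga$ with $\|g^{-1}\ga g-I\|<e^{-t}$. There is $t_0>0$ such that, for $t\ge t_0$, these matrices lie in a connected nilpotent subgroup \cite[Thm.~8.16]{Ra}. By Lie's theorem, $\dim\cA(x,t)\le6$ for such $t$. Moreover, $\cA(x,t)\supset\R I$, with equality exactly when $t\ge\tau(x)$, and
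$$\cA(x,t+2d(x,x'))\subset\cA(x',t).$$

Fix a large $\ell$. For a subspace $\cA$, let $u_\cA(x)$ be the proportion of $t\in[t_0,t_0+\ell]$ with $\cA(x,t)=\cA$. At each point, at most six of these numbers are non-zero, and their sum is $1$. Each $u_\cA$ is $4/\ell$-Lipschitz. So the functions $\chi_\cA=u_\cA/(\sum u_{\cA'}^2)^{1/2}$ satisfy $\sum\chi_\cA^2=1$ and $\sum|\nabla\chi_\cA|^2\le C\ell^{-2}$. Hence
$$|\nabla F|^2\ge\sum_\cA|\nabla(\chi_\cA F)|^2-C\ell^{-2}F^2 .$$
Integrate, and unfold each $\Ga$-conjugacy class of subspaces to the quotient by the stabilizer $\Ga_\cA$. If $\cA\ne\R I$, then $\cA$ is not invariant under conjugation by $G$. So $\Ga_\cA$ is not Zariski dense, and \eqref{sub} applies. We obtain
$$\int|\nabla F|^2\ge\int\big(2-\tfrac12\chi_{\R I}^2-C\ell^{-2}\big)F^2 .$$
Since $\chi_{\R I}=0$ where $\tau\ge t_0+\ell$, the lemma follows.
\end{proof}

For $v\in\fa^+$, put
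$$\Theta(v)=\rho(v)+|v|/\sqrt2,\qquad\mathsf N_v(g)=\#\{\ga\in\Ga:|\mu(g^{-1}\ga)-v|\le1\}.$$

\begin{prop}\label{Lp}
Let $2\le p\le2+\frac18$ and $\kappa>0$. There is $C=C(\Ga,p,\kappa)$ such that
$$\|\mathsf N_v\|_p\le Ce^{\Theta(v)+\kappa|v|}\quad\text{for all }v\in\fa^+ .$$
\end{prop}

\begin{proof}
Let $f_0=\sum_\ga1_{B(\ga o,1)}$ and $f_t=e^{t\Delta}f_0$. With $t_1$ as in Lemma \ref{thin} and $k>t_1$, let $w=\exp(\frac14\min(\max(\tau,t_1),k))$. Then $|\nabla\log w|^2\le\frac14\cdot1_{\{\tau\ge t_1\}}$. By Lemma \ref{thin},
$$\frac12\frac d{dt}\int w^2f_t^2=-\int|\nabla(wf_t)|^2+\int|\nabla w|^2f_t^2\le-\left(\tfrac32-\kappa\right)\int w^2f_t^2 .$$
Letting $k\to\infty$, we get $\|e^{\tau/4}f_t\|_2\le Ce^{-(3/2-\kappa)t}$.

Let $h_t$ be the heat kernel of $X$. For $x=go$, the group $g^{-1}\Ga g$ is $ce^{-\tau(x)}$-separated in the $8$-dimensional group $G$. So $\sum_\ga h_2(x,\ga x)\le Ce^{8\tau(x)}$. By the Cauchy--Schwarz inequality, $f_t\le Ce^{4\tau}\|f_{t-1}\|_2$ for $t\ge1$. Since $4(p-2)\le\frac12$, it follows that
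$$\|f_t\|_p^p\le C\|f_{t-1}\|_2^{p-2}\int e^{\tau/2}f_t^2\le Ce^{-p(3/2-\kappa)t}.$$

For $t\ge1$ and $|v|=O(t)$, Anker--Ji \cite{AJ} give
$$h_t(o,\exp(v)o)\ge c\,t^{-4}e^{-2t-\rho(v)-|v|^2/4t}.$$
Hence $\mathsf N_v\le Ct^4e^{2t+\rho(v)+|v|^2/4t}f_t$. Take $t=1+|v|/\sqrt2$. Then $\frac t2+\frac{|v|^2}{4t}\le\frac{|v|}{\sqrt2}+1$, and the proposition follows.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{rigid}}\label{s6}

\begin{prop}\label{exist}
Suppose that $\Ga_j<G$ are Zariski dense discrete subgroups of infinite covolume with $\delta_{\Ga_j}\to\frac32$. Then, for every $2<p\le2+\frac18$, there is a probability measure on $\cP$ which is invariant of degree $p$.
\end{prop}

\begin{proof}
The function $\psi_{\Ga_j}$ is concave \cite{Q1} and invariant under the opposition involution $\iota$. Since $v+\iota v=\rho(v)v_0$, we have $2\psi_{\Ga_j}(v)\le\rho(v)\psi_{\Ga_j}(v_0)$. Therefore
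$$\psi_{\Ga_j}(v_0)=2\delta_{\Ga_j}\to3=\Theta(v_0).$$
Choose $\e_j>0$ with $\e_j\to0$ and $3-\psi_{\Ga_j}(v_0)<\e_j^2$. By the definition of $\psi_{\Ga_j}$, there are arbitrarily long vectors $v_j\in\fa^+$, at angle less than $\e_j$ from $v_0$, with
$$\mathsf N_{v_j}(e)\ge e^{\Theta(v_j)-\e_j^2|v_j|}.$$
Put
$$k_j(h)=e^{-\Theta(\mu(h))-\e_j|\mu(h)-v_j|},\qquad F_j(g)=\sum_{\ga\in\Ga_j}k_j(g^{-1}\ga).$$
Let $F_j'$ be the part of this sum with $|\mu(g^{-1}\ga)-v_j|\ge3\e_j|v_j|$.

Apply Proposition \ref{Lp} with $\kappa=\e_j^2/2$, and sum over a net in $\fa^+$. For large $j$, this shows that $F_j\in L^p(\Ga_j\ba G)$ and $\|F_j'\|_p\le C_je^{-2\e_j^2|v_j|}$. On the other hand, $\log F_j$ is Lipschitz with an absolute constant, and $F_j(e)\ge ce^{-\e_j^2|v_j|}$. So $\|F_j\|_p\ge c_je^{-\e_j^2|v_j|}$. The constants $c_j,C_j$ do not depend on $v_j$. We choose $v_j$ so long that $|v_j|\ge j$ and
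\begin{equation}\label{small}
\|F_j'\|_p\le\e_j\|F_j\|_p .
\end{equation}

For $h=k\exp(\mu(h))k'$ with $k,k'\in K$, put $\zeta(h)=k\zeta^+$, making a Borel choice when $\mu(h)$ is singular. The measure
$$\nu_j(g)=\sum_{\ga\in\Ga_j}k_j(g^{-1}\ga)\,\delta_{\zeta(g^{-1}\ga)}$$
has mass $F_j(g)$. Let $m_j$ be the law of $\nu_j(g)/F_j(g)\in\cP$ under the probability measure $F_j^p\,dg/\|F_j\|_p^p$ on $\Ga_j\ba G$. Let $m$ be a subsequential limit of the $m_j$.

Fix $g_0\in G$. The following limits hold as $j\to\infty$, uniformly over $h$ with $|\mu(h)-v_j|<3\e_j|v_j|$. Both simple roots tend to infinity on $\mu(h)$. So, writing $\zeta(h)=(\xi,\omega)$, the distance from $\zeta(g_0^{-1}h)$ to $g_0^{-1}\zeta(h)$ tends to zero, and
$$\rho(\mu(g_0^{-1}h))-\rho(\mu(h))=\log\big(|g_0^{-1}\xi||g_0^T\omega|\big)+o(1).$$
The vector $\mu(g_0^{-1}h)-\mu(h)$ is bounded, the direction of $\mu(h)$ tends to that of $v_0$, and the differential of $\Theta$ at $v_0$ is $\frac32\rho$. Hence
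$$k_j(g_0^{-1}h)/k_j(h)=P(g_0,\zeta(h))+o(1).$$
It follows that, for each $\varphi\in C(\F)$,
$$\big|\nu_j(gg_0)[\varphi]-\nu_j(g)^{g_0}[\varphi]\big|\le o(1)F_j(g)+CF_j'(g).$$
Both measures on the left have mass comparable to $F_j(g)$. By \eqref{small} and uniform continuity, every continuous function $\Phi$ of a measure which is homogeneous of degree $p$ satisfies
$$\int\big|\Phi(\nu_j(gg_0))-\Phi(\nu_j(g)^{g_0})\big|\,dg=o(\|F_j\|_p^p).$$
Since $dg$ is right invariant, $\int\Phi(\nu^{g_0})\,dm=\int\Phi\,dm$.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
If the theorem fails, then by \eqref{T} there is a sequence $\Ga_j$, possibly constant, as in Proposition \ref{exist}. For $p$ close to $2$, this contradicts Theorem \ref{none}.\qed

\subsection*{Proof of Theorem \ref{rigid}}
If $\Ga$ is Zariski dense, it is a lattice by Theorem \ref{main}. Otherwise, since $\delta_\Ga>\frac32-\e\ge1$, Lemma \ref{nondense} gives the second alternative.\qed

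\end{document}
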